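# The Batyrev–Manin conjecture for symmetric powers of toric Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a number field $k$ and an integer $d\geqslant 2$. For all but finitely many smooth split toric Fano varieties $X$ over $k$, we obtain an asymptotic formula for the number of points of degree $d$ and bounded anticanonical height, outside a proper closed subset of $\operatorname{Sym}^dX$. This proves the thin set form of the Batyrev–Manin conjecture for these symmetric powers and this height. Over $\mathbb Q$ it suffices that $\dim X$ exceed an absolute constant times $d(\log d)^2$. The main step is an upper bound over each extension $K/k$ which saves a large power of the discriminant.

## 1. Introduction and main results

### 1.1. Introduction

Let $k$ be a number field, let $d\geqslant2$, and let $X$ be a smooth projective split toric variety over $k$, of dimension $n$ and Picard rank $r$, with open torus $T$. A closed point of $X$ of degree $d$ defines a rational point of
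$$\operatorname{Sym}^dX=X^d/\mathfrak S_d .$$
The other rational points of this variety are the reducible cycles, which form a thin set. For $n\geqslant3$, the conjecture of Batyrev and Manin [BM], in its thin set form, predicts that the number of rational points of anticanonical height at most $B$ outside a suitable thin set is asymptotic to a constant times $B(\log B)^{r-1}$ (see section 4.1). The torus acts on $\operatorname{Sym}^dX$ with general orbits of codimension $n(d-1)$. The theorems on compactifications of groups and homogeneous spaces, from [BT] to the recent work [TBTT], therefore do not apply to it in general.

Most of the earlier work concerns $X=\mathbb P^n$. Over $\mathbb Q$, Schmidt [Sc1] settled the case $d=2$, and Gao [Ga] the case $n>d\geqslant3$. Over any number field, Masser and Vaaler [MV] treated $n=1$. Widmer [Wi] treated $n>5d/2+4+2/(d[k:\mathbb Q])$, and Guignard [Gu] treated prime $d$ with $n>d+2$.

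For surfaces and $d=2$ an extra logarithm appears. Le Rudulier [LR] proved the conjecture for $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$. Balestrieri, Destagnol, Lyczak, Park and Rome [BDLPR] proved it for a family of non-split quadrics. They also set up a general framework for quadratic points on weak Fano varieties, which requires as input a count of $K$-points that is uniform in the field $K$. In dimension at least $3$, we know of no published asymptotic formula beyond projective spaces and their linear subvarieties.

Uniformity is also the difficulty for toric varieties. Over each fixed field $K$, Batyrev and Tschinkel [BT] proved that
$$\#\{x\in T(K):H_K(x)\leqslant B\}\sim c(X_K)\,B(\log B)^{r-1},\tag{1.1}$$
where $H_K$ is the standard anticanonical height, recalled in (2.1), and $c(X_K)>0$ is Peyre's constant [Pe]. However, points of height at most $B$ generate fields whose discriminant can be as large as a power of $B$, and (1.1) gives no control over these fields.

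### 1.2. Results

For a closed point $P$ of $T$ with residue field $K$, represented by $x\in T(K)$, put $H(P)=H_K(x)$. For an open subset $U\subset\operatorname{Sym}^dT$, put
$$\mathcal N(B;U)=\#\{P\text{ closed point of }T:\ \deg P=d,\ P\in U(k),\ H(P)\leqslant B\}.$$
Throughout, $K$ runs over the extensions of $k$ of degree $d$, up to $k$-isomorphism. We write $D=d[k:\mathbb Q]$, and $\Delta_K$ is the absolute value of the discriminant of $K/\mathbb Q$.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Suppose that $X$ is Fano and that*
$$n\geqslant C\,d\,\min\{d,(\log D)^2\}.$$
*Then, for every sufficiently small dense open subset $U\subset\operatorname{Sym}^dT$,*
$$\mathcal N(B;U)\sim\Bigg(\sum_K\frac{c(X_K)}{\#\operatorname{Aut}(K/k)}\Bigg)B(\log B)^{r-1}\qquad(B\to\infty),\tag{1.2}$$
*and the series converges.*

There are finitely many smooth split toric Fano varieties in each dimension. For given $d$, the theorem therefore covers all but finitely many of them.

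For $x\in T(K)$, let $[x]\in(\operatorname{Sym}^dT)(k)$ be the cycle formed by its $d$ conjugates over $k$. Let $\mathcal N_K(B;U)$ count the $x\in T(K)$ with $[x]\in U$ and $H_K(x)\leqslant B$. Theorem 1.1 rests on the following uniform estimate.

**Theorem 1.2.** *Put $c_0=2^{-54}$. If $X$ is Fano and $n\geqslant d$, there is a dense open subset $U\subset\operatorname{Sym}^dT$ such that, for all $K$ and all $B\geqslant2$,*
$$\mathcal N_K(B;U)\ll_{k,d,X}\Delta_K^{-c_0n/d}\,B(\log B)^{r-1}.$$

For one class of varieties, which need not be Fano, the dimension can be much smaller. We say that $X$ is *additive* if $n$ of the primitive ray generators of its fan form a basis of the lattice, and all the others have non-positive coordinates in this basis. By [AR], this means that $X$ is also an equivariant compactification of $\mathbb G_a^n$.

**Theorem 1.3.** *Suppose that $X$ is additive. Then the conclusion of Theorem 1.1 holds if $n\geqslant2d+3$, and also if $d=2$ and $n\geqslant3$.*

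**Remarks.**

- Over $\mathbb Q$, the range in Theorem 1.1 is within a factor $O((\log d)^2)$ of Gao's range for $\mathbb P^n$. We have not tried to make $C$ small, and we obtain no error term in (1.2).
- The condition $n\geqslant3$ in Theorem 1.3 cannot be weakened, by Schmidt's result for $\mathbb P^2$.
- The proofs also give (1.2) when the residue field is restricted to any non-empty family of extensions, the series being restricted in the same way.

## 2. Notation

Implied constants may depend on $k$, $d$, $X$ and the parameters $\varepsilon,\vartheta$. They do not depend on $K$ unless we say so. For a place $w$ of $K$, we denote by $|\cdot|_w$ the modulus of $K_w$, so that $\prod_w|z|_w=1$ for $z\in K^\times$. The absolute norm of an ideal $\mathfrak a$ is $\mathrm N\mathfrak a$.

Let $N$ be the cocharacter lattice of $T$, let $M$ be its dual, and let $V\subset N$ be the set of the $n+r$ primitive ray generators. Every $u\in N_{\mathbb R}$ has a unique expression
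$$u=\sum_{\rho\in V}\lambda_\rho(u)\,\rho,\qquad\lambda_\rho(u)\geqslant0,$$
in which the $\rho$ with $\lambda_\rho(u)>0$ generate a cone of the fan. The functions $\lambda_\rho$ are piecewise linear, and they take integer values on $N$ because $X$ is smooth. Put $\psi=\sum_\rho\lambda_\rho$, so that $\psi(u)\asymp\|u\|$.

For $x\in T(K)$, define $u_w(x)\in N_{\mathbb R}$ by $\langle m,u_w(x)\rangle=-\log|x^m|_w$ for all $m\in M$. The anticanonical height is
$$H_K(x)=\exp\sum_w\psi(u_w(x)).\tag{2.1}$$
At a prime $\mathfrak p$ we have $u_{\mathfrak p}(x)=\nu_{\mathfrak p}\log\mathrm N\mathfrak p$ with $\nu_{\mathfrak p}\in N$. We attach to $x$ the integral ideals
$$\mathfrak z_\rho=\prod_{\mathfrak p}\mathfrak p^{\lambda_\rho(\nu_{\mathfrak p})}\qquad(\rho\in V).$$
These are the ideal-theoretic version of the universal torsor coordinates of [Sa].

Fix a basis of $N$, and let $\lfloor u\rfloor\in N$ be obtained by rounding down each coordinate of $u$. The *type* of $x$ is the pair $(\mathbf y,\mathbf t)$ given by
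$$y_\rho=\lfloor\log\mathrm N\mathfrak z_\rho\rfloor\quad(\rho\in V),\qquad t_w=\lfloor u_w(x)\rfloor\quad(w\mid\infty).$$
We write $|\mathbf y|=\sum_\rho y_\rho$ and $\psi(\mathbf t)=\sum_{w\mid\infty}\psi(t_w)$.

**Lemma 2.1.** *If $x\in T(K)$ has type $(\mathbf y,\mathbf t)$, then*
$$x^m\mathcal O_K=\prod_{\rho}\mathfrak z_\rho^{\langle m,\rho\rangle}\quad(m\in M),\tag{2.2}$$
$$\log H_K(x)=|\mathbf y|+\psi(\mathbf t)+O(1),\tag{2.3}$$
$$\sum_\rho y_\rho\,\rho+\sum_{w\mid\infty}t_w=O(1).\tag{2.4}$$
*Moreover, only $O(1)$ points share the same ideals $(\mathfrak z_\rho)$ and the same $\mathbf t$.*

*Proof.* The first two formulas follow from the definitions, and the third is the product formula $\sum_wu_w(x)=0$. If two points have the same ideals and the same $\mathbf t$, the coordinates of their quotient are algebraic integers of degree at most $D$ with bounded conjugates. There are $O(1)$ such numbers. $\square$

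Let $\mathcal A_K(\mathbf y,\mathbf t)$ be the number of $x\in T(K)$ of type $(\mathbf y,\mathbf t)$, and let $\mathcal A_K(\mathbf y,\mathbf t;U)$ count those with $[x]\in U$.

## 3. Proof of the theorems

We fix some of the ideals $\mathfrak z_\rho$ and count the others as lattice points. This saves a power of $\Delta_K$ for each ray $\rho$ with $y_\rho$ large, provided that the rays used form part of a basis of $N$.

Two arguments ensure that enough such rays exist. If the rays with $y_\rho$ large span a subspace of large dimension, then many of them form part of a basis (Lemma 3.4). If they do not, an auxiliary polynomial bounds the discriminant in terms of the remaining $y_\rho$ and of $\psi(\mathbf t)$ (Lemma 3.6).

### 3.1. Reduction to a fixed field and a fixed type

If $U$ contains only cycles without multiple points, then $[x]\in U$ implies $k(x)=K$. In that case
$$\mathcal N(B;U)=\sum_K\frac{\mathcal N_K(B;U)}{\#\operatorname{Aut}(K/k)}.\tag{3.1}$$

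**Lemma 3.1.** *Let $0\leqslant\vartheta<1$, and let $g_K$ be positive numbers such that, for all $K$, $\mathbf y$ and $\mathbf t$,*
$$\mathcal A_K(\mathbf y,\mathbf t;U)\ll g_K\,e^{|\mathbf y|+\vartheta\psi(\mathbf t)}.\tag{3.2}$$
*Then $\mathcal N_K(B;U)\ll g_KB(\log B)^{r-1}$ for $B\geqslant2$.*

*Proof.* Since the fan is complete, there is a linear relation among the elements of $V$ whose coefficients are all positive. The linear map $\mathbf y\mapsto(\sum y_\rho\rho,|\mathbf y|)$ therefore has rank $n+1$. It follows that, for given $\mathbf t$ and $j$, there are $O((1+j)^{r-1})$ solutions of (2.4) with $|\mathbf y|=j$. Summing over the solutions with $|\mathbf y|\leqslant\log B-\psi(\mathbf t)+O(1)$, we get
$$\sum_{\mathbf y}e^{|\mathbf y|}\ll e^{-\psi(\mathbf t)}B(\log B)^{r-1}.\tag{3.3}$$
The lemma follows from (2.3), since $\sum_{\mathbf t}e^{-(1-\vartheta)\psi(\mathbf t)}\ll1$. $\square$

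### 3.2. Counting with the factorisation

Given a fractional ideal $\mathfrak a$ of $K$ and radii $R_w>0$ for $w\mid\infty$, we call
$$\mathcal B=\{z\in\mathfrak a:\ |z|_w\leqslant R_w\text{ for all }w\mid\infty\}$$
a *box of size* $Z=(\mathrm N\mathfrak a)^{-1}\prod_wR_w$. As in [Wi], we use the smallest height of a generator,
$$\delta_K=\min_{k(\xi)=K}\ \prod_w\max(1,|\xi|_w).$$
Part (ii) of the next lemma is Silverman's inequality [Si].

**Lemma 3.2.** *Let $\mathcal B$ be a box of size $Z$.*

*(i) If $\mathcal B$ contains a basis of $K$ over $k$, then $\#\mathcal B\ll Z\Delta_K^{-1/2}$.*

*(ii) We have $\Delta_K\ll\delta_K^{2d-2}$.*

*(iii) In all cases, $\#(\mathcal B\smallsetminus\{0\})\ll Z\min(Z,\delta_K)^{-1/2}$.*

*Proof.* Give $K\otimes\mathbb R$ the norm $\|z\|=\max_w(|z|_w/R_w)^{1/[K_w:\mathbb R]}$. Its unit ball has volume $\asymp\prod R_w$, and $\mathfrak a$ has covolume $\asymp\Delta_K^{1/2}\mathrm N\mathfrak a$.

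(i) Multiplying the given basis by an integral basis of $k$ gives $D$ independent vectors of $\mathfrak a$ of norm $O(1)$. So $\mathfrak a$ has a fundamental domain of diameter $O(1)$, and it remains to compare volumes.

(ii) Let $\xi$ realise $\delta_K$. The elements $1,\xi,\dots,\xi^{d-1}$ lie in the box with ideal $(\mathcal O_K+\xi\mathcal O_K)^{d-1}$ and radii $\max(1,|\xi|_w)^{d-1}$. Its size is $\delta_K^{d-1}$, so (i) gives $1\ll\delta_K^{d-1}\Delta_K^{-1/2}$.

(iii) A non-zero $z\in\mathfrak a$ satisfies $\mathrm N\mathfrak a\leqslant\prod_{w\mid\infty}|z|_w$, whence $\|z\|\geqslant Z^{-1/D}$. We may assume that $\mathcal B$ has a non-zero element $z_0$, so that $Z\geqslant1$.

Suppose that the ratios $z/z_0$, for $z\in\mathcal B$, generate $K$ over $k$. Then at most $d$ of them suffice, and some combination of these with integer coefficients $O(1)$ is a primitive element. Its height is $O(Z)$, so $\delta_K\ll Z$.

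Put $Z_0=c\,\delta_K$ with $c>0$ small enough. If $Z\leqslant Z_0$, it follows that $\mathcal B\subset z_0K'$ for a proper subfield $K'$. The points of $\mathcal B$ are then $Z^{-1/D}$-separated and lie in a real subspace of dimension at most $D/2$. Hence $\#\mathcal B\ll Z^{1/2}$.

If $Z>Z_0$, cover the unit ball by $O(Z/Z_0)$ balls of radius $\frac12(Z_0/Z)^{1/D}$. Differences of points of $\mathfrak a$ in one of these balls lie in a box of size $Z_0$. Each ball thus contains $O(1+Z_0^{1/2})$ points, and $\#\mathcal B\ll Z\delta_K^{-1/2}$. $\square$

**Lemma 3.3.** *Let $S_0\subset V$ be part of a basis of $N$, possibly empty. For every $\varepsilon>0$,*
$$\mathcal A_K(\mathbf y,\mathbf t)\ll\Delta_K^\varepsilon\,e^{|\mathbf y|}\prod_{\rho\in S_0}\min(e^{y_\rho},\delta_K)^{-1/2}.$$

*Proof.* The number of integral ideals of norm at most $Z\geqslant1$ is $O(\Delta_K^\varepsilon Z)$. Indeed, we may assume $\varepsilon<1/2$ and move the contour in
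$$\sum_{\mathfrak a}e^{-\mathrm N\mathfrak a/Z}=\frac1{2\pi i}\int_{(2)}\zeta_K(s)\Gamma(s)Z^s\,ds$$
to $\Re s=1-\varepsilon$, using the convexity bound $(s-1)\zeta_K(s)\ll\Delta_K^\varepsilon(1+|s|)^{D+1}$ in this strip. After renaming $\varepsilon$, there are thus $O(\Delta_K^\varepsilon\prod_{\rho\notin S_0}e^{y_\rho})$ choices for the ideals $\mathfrak z_\rho$ with $\rho\notin S_0$. Fix a choice which comes from a point of the given type.

For $\rho\in S_0$, take $m_\rho\in M$ with value $1$ on $\rho$ and $0$ on the rest of $S_0$. By (2.2),
$$x^{m_\rho}\mathcal O_K=\mathfrak a_\rho\mathfrak z_\rho,\qquad\mathfrak a_\rho=\prod_{\rho'\notin S_0}\mathfrak z_{\rho'}^{\langle m_\rho,\rho'\rangle}.\tag{3.4}$$
Also $|x^{m_\rho}|_w\asymp e^{-\langle m_\rho,t_w\rangle}$ for $w\mid\infty$. So $x^{m_\rho}$ lies in a fixed box with ideal $\mathfrak a_\rho$ and radii $\asymp e^{-\langle m_\rho,t_w\rangle}$. Taking norms in (3.4) shows that this box has size $\asymp e^{y_\rho}$. Lemma 3.2(iii) bounds the number of values of $x^{m_\rho}$, and hence of $\mathfrak z_\rho$. The last assertion of Lemma 2.1 completes the proof. $\square$

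### 3.3. Two lemmas on Fano polytopes

In sections 3.3 and 3.4 we assume that $X$ is Fano and $n\geqslant d$. Then $\psi$ is convex, hence subadditive. A theorem of Casagrande [Ca] gives $\#V\leqslant3n$. We use two consequences.

First, a point $u\in N$ with $\psi(u)\leqslant j$ is a sum of at most $j$ elements of $V$. For every integer $j\geqslant0$, therefore,
$$\#\{u\in N:\psi(u)\leqslant j\}\leqslant\binom{3n+j}{j}.\tag{3.5}$$

Second, the convex set $\{\psi\leqslant1\}$ is a union of at most $2^{3n}$ simplices of volume $1/n!$, one for each maximal cone. It contains every simplex with vertices in $V\cup\{0\}$. Hence
$$|\det(\rho_1,\dots,\rho_n)|\leqslant2^{3n}\qquad(\rho_1,\dots,\rho_n\in V).\tag{3.6}$$

**Lemma 3.4.** *If $S\subset V$ spans a subspace of dimension at least $n/2$, then $S$ contains at least $2^{-24}n$ elements which form part of a basis of $N$.*

*Proof.* Let $S_0\subset S$ be maximal among the subsets which form part of a basis, and put $j=\lfloor2^{-24}n\rfloor$. Suppose that $\#S_0\leqslant j$. Since $S_0$ is non-empty, $j\geqslant1$.

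By maximality, no element of $S$ has primitive image in the lattice $N'=N/\mathbb ZS_0$. The images span a space of dimension $s\geqslant n/2-j\geqslant n/4$. Choose $\rho_1,\dots,\rho_s\in S$ with independent images, and write these images as $p_ib_i$, with $b_i\in N'$ and integers $p_i\geqslant2$.

For $I\subset\{1,\dots,s\}$ of cardinality $4j$, the points $\sum_{i\in I}b_i$ are pairwise distinct. Each of them lifts to a point of $N$ of the form
$$u_I=\sum_{i\in I}\frac{\rho_i}{p_i}+\sum_{\rho\in S_0}a_\rho\,\rho,\qquad0\leqslant a_\rho<1.$$
Subadditivity gives $\psi(u_I)\leqslant2j+j=3j$. By (3.5),
$$\Big(\frac n{16j}\Big)^{4j}\leqslant\binom s{4j}\leqslant\binom{3n+3j}{3j}\leqslant\Big(\frac{2en}j\Big)^{3j}.$$
Thus $n/j\leqslant16^4(2e)^3<2^{24}$, which contradicts the definition of $j$. $\square$

For $S\subset V$, let $M_S\subset M$ be the lattice of characters orthogonal to $S$. Let $T_S$ be the quotient of $T$ with character group $M_S$. For a root of unity $\zeta$ and $u\in N$, let $\zeta^u$ be the point of $T_S$ at which $m\in M_S$ takes the value $\zeta^{\langle m,u\rangle}$.

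**Lemma 3.5.** *Let $S\subset V$ span a subspace of dimension less than $n/2$. There are positive integers $R,\mu$ with $\mu\geqslant2^{-23}nR$, and a non-zero Laurent polynomial $F_S\in\mathbb Z[M_S]$, with the following properties.*

*(i) Every exponent $m$ occurring in $F_S$ satisfies $|\langle m,\rho\rangle|\leqslant R$ for all $\rho\in V$.*

*(ii) $F_S$ vanishes to order at least $\mu$ at $\zeta^u$ whenever $\zeta$ has order at most $d$ and $\psi(u)\leqslant n$.*

*Proof.* Let $\ell>n/2$ be the rank of $M_S$. The map $m\mapsto(\langle m,\rho\rangle)_\rho$ identifies $M_S$ with a lattice $\Gamma$ in an $\ell$-dimensional subspace of $\mathbb R^V$. We first bound its covolume.

Extend a basis $m_1,\dots,m_\ell$ of $M_S$ to a basis of $M$. Given $\rho_1,\dots,\rho_\ell\in V$, adjoin to them $n-\ell$ independent elements of $S$. The resulting $n\times n$ matrix of pairings is block triangular. Its determinant is the product of $\det(\langle m_i,\rho_j\rangle)_{i,j\leqslant\ell}$ and a non-zero integer. By (3.6), every such $\ell\times\ell$ minor is at most $2^{3n}$ in absolute value. There are at most $2^{3n}$ minors, so the Cauchy–Binet formula gives
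$$\operatorname{covol}\Gamma\leqslant2^{9n/2}\leqslant2^{9\ell}.$$

By Vaaler's theorem [Va], every $\ell$-dimensional central section of the cube $[-R,R]^V$ has volume at least $(2R)^\ell$. As $R\to\infty$, at least $(1+o(1))(2^{-8}R)^\ell$ elements of $M_S$ therefore satisfy the inequalities in (i).

By (3.5), the number of points in (ii) is at most $d^22^{4n}\leqslant2^{6n}\leqslant2^{12\ell}$. Take $\mu=\lceil2^{-22}\ell R\rceil$. Since $\ell!\geqslant(\ell/e)^\ell$, the number of linear conditions imposed by (ii) is at most
$$2^{12\ell}\binom{\mu+\ell-1}{\ell}\leqslant(1+o(1))\,(2^{-10}eR)^\ell .$$
For large $R$ there are more unknowns than conditions. The set of points in (ii) is stable under $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, so the space of solutions is defined over $\mathbb Q$. It therefore contains a non-zero element with integer coefficients. $\square$

### 3.4. A uniform upper bound

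Fix a polynomial $F_S$ for each $S$ as in Lemma 3.5. The function
$$\prod_S\ \prod_{1\leqslant i\neq j\leqslant d}F_S(x^{(i)}/x^{(j)})$$
is regular, symmetric and non-zero on $T^d$. Let $U_0\subset\operatorname{Sym}^dT$ be the dense open subset where it does not vanish. Since $F_\varnothing(1)=0$, the cycles in $U_0$ have no multiple points.

**Lemma 3.6.** *Let $x\in T(K)$ have type $(\mathbf y,\mathbf t)$, with $[x]\in U_0$. If $S\subset V$ spans a subspace of dimension less than $n/2$, then*
$$\log\Delta_K\leqslant2^{25}\,\frac dn\Big(\sum_{\rho\notin S}y_\rho+\psi(\mathbf t)\Big)+O(1).$$

*Proof.* Put $\Lambda_w=\sum_{\rho\notin S}\lambda_\rho(u_w(x))$ and $\Lambda=\sum_w\Lambda_w$. Then
$$\Lambda\leqslant\sum_{\rho\notin S}y_\rho+\psi(\mathbf t)+O(1).\tag{3.7}$$
We apply the product formula to
$$\Xi=\prod_{\sigma\neq\tau}F_S(\sigma x/\tau x)\in k^\times,$$
where $\sigma,\tau$ run over the $k$-embeddings of $K$ into an algebraic closure.

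Let $v$ be a place of $k$. Extend $|\cdot|_v$ to $\overline{k_v}$, and regard the embeddings as taking values in $\overline{k_v}$. A place $w\mid v$ is induced by exactly $[K_w:k_v]$ embeddings $\sigma$, and for these $|\sigma z|_v=|z|_w^{1/[K_w:k_v]}$. Put $\Lambda_\sigma=\Lambda_w/[K_w:k_v]$.

Each exponent $m$ of $F_S$ is orthogonal to $S$, so Lemma 3.5(i) gives $|\langle m,u_w(x)\rangle|\leqslant R\Lambda_w$. Therefore
$$\log|F_S(\sigma x/\tau x)|_v\leqslant R(\Lambda_\sigma+\Lambda_\tau)+O(\mathbf 1_{v\mid\infty}).\tag{3.8}$$
The sum of the right-hand sides, over all pairs and all $v$, is $2(d-1)R\Lambda+O(1)$.

We improve (3.8) at ramified primes. Call a prime $\mathfrak p$ of $K$ *good* if its residue characteristic exceeds $d$ and $\Lambda_{\mathfrak p}\leqslant n\log\mathrm N\mathfrak p$. Let $\mathfrak p\mid v$ be good, with ramification index $e_{\mathfrak p}$ and residue degree $f_{\mathfrak p}$ over $k$. Let $K_0$ be the maximal unramified subextension of $K_{\mathfrak p}/k_v$. The ramification is tame, so $K_{\mathfrak p}$ has a uniformiser $\varpi$ with $\varpi^{e_{\mathfrak p}}\in K_0$.

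There are $f_{\mathfrak p}e_{\mathfrak p}(e_{\mathfrak p}-1)$ ordered pairs $\sigma\neq\tau$ which induce $\mathfrak p$ and agree on $K_0$. For such a pair, $\zeta=\sigma\varpi/\tau\varpi$ is a root of unity of order at most $d$. Every unit of $K_{\mathfrak p}$ is congruent modulo $\varpi$ to a unit of $K_0$. Hence
$$\sigma z/\tau z\equiv\zeta^{\operatorname{ord}_{\mathfrak p}z}\pmod{\sigma\varpi}\qquad(z\in K_{\mathfrak p}^\times).$$

Put $u=\sum_{\rho\notin S}\lambda_\rho(\nu_{\mathfrak p})\rho\in N$. Then $\operatorname{ord}_{\mathfrak p}(x^m)=\langle m,u\rangle$ for $m\in M_S$, and $\psi(u)\leqslant n$ because $\mathfrak p$ is good. In the coordinates given by a basis of $M_S$, the image of $\sigma x/\tau x$ in $T_S$ is thus
$$\zeta^u\cdot(1+\xi_1,\dots,1+\xi_\ell),\qquad|\xi_i|_v\leqslant|\sigma\varpi|_v .$$
The expansion of $F_S$ in powers of the $\xi_i$ has coefficients in $\mathbb Z[\zeta]$. By Lemma 3.5(ii), it has no term of degree less than $\mu$. For these pairs we obtain
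$$\log|F_S(\sigma x/\tau x)|_v\leqslant\mu\log|\sigma\varpi|_v=-\frac{\mu\log\mathrm N\mathfrak p}{e_{\mathfrak p}f_{\mathfrak p}}.$$

Use this bound where it applies, and (3.8) elsewhere. Since all the $\Lambda_\sigma$ are non-negative, the product formula gives
$$\sum_{\mathfrak p\text{ good}}(e_{\mathfrak p}-1)\log\mathrm N\mathfrak p\leqslant\frac{2dR}\mu\Lambda+O(1)\leqslant2^{24}\,\frac dn\Lambda+O(1).$$
Any other prime of residue characteristic greater than $d$ satisfies $\log\mathrm N\mathfrak p<\Lambda_{\mathfrak p}/n$. The corresponding sum over these primes is therefore at most $d\Lambda/n$.

By Dedekind's theorem on the different, $\log\Delta_K$ equals the total of these two sums up to $O(1)$. Indeed, the contributions of $\Delta_k$ and of the residue characteristics at most $d$ are bounded in terms of $k$ and $d$. The lemma now follows from (3.7). $\square$

**Proposition 3.7.** *For all $K$, $\mathbf y$ and $\mathbf t$,*
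$$\mathcal A_K(\mathbf y,\mathbf t;U_0)\ll\Delta_K^{-c_0n/d}\,e^{|\mathbf y|+\psi(\mathbf t)/2}.$$

*Proof.* We may assume that the left-hand side is non-zero. Put
$$S=\{\rho\in V:\ y_\rho\geqslant2^{-28}d^{-1}\log\Delta_K\}.$$

Suppose first that $S$ spans a subspace of dimension at least $n/2$. Take $S_0\subset S$ as in Lemma 3.4. By Lemma 3.2(ii), $\min(e^{y_\rho},\delta_K)\gg\Delta_K^{2^{-28}/d}$ for each $\rho\in S_0$. Lemma 3.3 then gives
$$\mathcal A_K(\mathbf y,\mathbf t)\ll\Delta_K^{\varepsilon-2^{-53}n/d}\,e^{|\mathbf y|}.$$

Otherwise Lemma 3.6 applies. Since $\#V\leqslant3n$, it gives
$$\log\Delta_K\leqslant\tfrac38\log\Delta_K+2^{25}\,\frac dn\psi(\mathbf t)+O(1).$$
Thus $\psi(\mathbf t)\geqslant2^{-26}(n/d)\log\Delta_K-O(1)$. Lemma 3.3 with $S_0=\varnothing$ now gives
$$\mathcal A_K(\mathbf y,\mathbf t)\ll\Delta_K^\varepsilon e^{|\mathbf y|}\ll\Delta_K^{\varepsilon-2^{-27}n/d}\,e^{|\mathbf y|+\psi(\mathbf t)/2}.$$
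In both cases we take $\varepsilon=c_0$ and use $n\geqslant d$. $\square$

Theorem 1.2 follows from Proposition 3.7 and Lemma 3.1, with $U=U_0$.

### 3.5. Proof of the asymptotic formula

Here $X$ is again any smooth projective split toric variety. We first check that closed subsets are negligible over a fixed field. For subvarieties over $\mathbb Q$, compare [Hu, section 8].

**Lemma 3.8.** *Fix $K$ and a dense open subset $U\subset\operatorname{Sym}^dT$. The case $d=1$ is allowed. Then*
$$\mathcal N_K(B;U)\sim c(X_K)B(\log B)^{r-1}.$$

*Proof.* Constants may now depend on $K$ and $U$. By (1.1), it suffices to show that the points with $[x]\notin U$ contribute $o(B(\log B)^{r-1})$.

Let $S_0=\{\rho_1,\dots,\rho_n\}$ generate a maximal cone, and let $x_1,\dots,x_n$ be the dual coordinates. If $[x]\notin U$, a fixed non-zero polynomial vanishes at the $nd$ conjugates $\sigma x_i$. Fix the type of $x$ and the ideals $\mathfrak z_\rho$ for $\rho\notin S_0$. As in Lemma 3.3, $x_i$ lies in a box with ideal $\mathfrak a_{\rho_i}$, radii $R_{i,w}$ and size $Z_i\asymp e^{y_{\rho_i}}$.

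Minkowski's theorem provides a non-zero $\beta_i\in\mathfrak a_{\rho_i}^{-1}$ with $|\beta_i|_w\ll Z_i^{[K_w:\mathbb R]/D}/R_{i,w}$ for all $w\mid\infty$. Then $\beta_ix_i\in\mathcal O_K$, and its $D$ coordinates in a fixed integral basis are $O(Z_i^{1/D})$. The conjugates $\sigma x_i$ are independent linear forms in these $nD$ integers. These integers therefore satisfy a non-trivial polynomial equation of bounded degree.

The usual bound for the number of zeros of a polynomial in a product of intervals now applies. After summing over the ideals that we fixed, we find that the number of points of the given type with $[x]\notin U$ is
$$\ll e^{|\mathbf y|}\sum_{i=1}^ne^{-y_{\rho_i}/D}.$$

By (3.3) and dominated convergence, we may fix $\mathbf t$ and $i$. Let $Y\geqslant1$. The terms with $y_{\rho_i}>Y$ contribute $O(e^{-Y/D}B(\log B)^{r-1})$.

Consider the terms with $y_{\rho_i}\leqslant Y$ and $|\mathbf y|=j$. By (2.4), $\mathbf y$ is at bounded distance from the $r$-dimensional space of linear relations among the elements of $V$. The forms $y_{\rho_i}$ and $|\mathbf y|$ are non-zero on that space, since it contains a positive vector. If they are independent there, the number of terms is $O_{Y,\mathbf t}((1+j)^{r-2})$. If they are proportional, there is no term for large $j$. In both cases the contribution is $o(B(\log B)^{r-1})$. We conclude by letting $Y\to\infty$. $\square$

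**Proposition 3.9.** *Let $U_1\subset\operatorname{Sym}^dT$ be a dense open subset whose cycles have no multiple points. Suppose that (3.2) holds for $U_1$, with $\vartheta<1$ and $\sum_Kg_K<\infty$. Then (1.2) holds for every dense open $U\subset U_1$, and the series converges.*

*Proof.* Divide (3.1) by $B(\log B)^{r-1}$. By Lemma 3.1, the term indexed by $K$ is $O(g_K)$, uniformly in $B\geqslant2$. By Lemma 3.8, it tends to $c(X_K)/\#\operatorname{Aut}(K/k)$. The result follows by dominated convergence. $\square$

*Proof of Theorem 1.1.* The number of $K$ with $\Delta_K\leqslant Y$ is $O(Y^\theta)$, where one may take $\theta=(d+2)/4$ by Schmidt [Sc2]. By Lemke Oliver and Thorne [LOT], one may also take $\theta=C_1(\log D)^2$ with $C_1$ absolute. For $C$ large enough, the hypothesis implies $n\geqslant d$ and $c_0n/d>\theta$ for the smaller of these two values. Then $\sum_K\Delta_K^{-c_0n/d}$ converges, and Propositions 3.7 and 3.9 give the theorem. $\square$

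### 3.6. The additive case

*Proof of Theorem 1.3.* Let $S_0=\{\rho_1,\dots,\rho_n\}$ be the basis in the definition of an additive variety. Let $m_1,\dots,m_n$ be the dual basis, and put $x_i=x^{m_i}$. Let $U_1$ be the set of cycles on which each coordinate takes $d$ distinct values. Thus $[x]\in U_1$ means that $k(x_i)=K$ for all $i$.

We follow the proof of Lemma 3.3. The exponents in the definition (3.4) of $\mathfrak a_{\rho_i}$ are now non-positive, so $1\in\mathfrak a_{\rho_i}$. Replace each radius $R_w$ of the box containing $x_i$ by $\max(1,R_w)$. The enlarged box contains both $1$ and $x_i$, and it has size
$$Z_i\asymp\exp\Big(y_{\rho_i}+\sum_{w\mid\infty}\max(0,\langle m_i,t_w\rangle)\Big).$$
Since $\langle m_i,u\rangle\leqslant\lambda_{\rho_i}(u)$ for all $u$, we have $\prod_iZ_i\ll\exp(\sum_iy_{\rho_i}+\psi(\mathbf t))$.

The height of $x_i$ is at most $Z_i$, so $Z_i\geqslant\delta_K$. By Lemma 3.2(iii), the box has $O(Z_i\delta_K^{-1/2})$ non-zero elements. If $d=2$, it contains a basis of $K/k$, and Lemma 3.2(i) gives $O(Z_i\Delta_K^{-1/2})$.

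Put $E_K=\Delta_K$ if $d=2$, and $E_K=\delta_K$ otherwise. We have shown that
$$\mathcal A_K(\mathbf y,\mathbf t;U_1)\ll\Delta_K^\varepsilon E_K^{-n/2}\,e^{|\mathbf y|+\psi(\mathbf t)}.$$
Lemma 3.3 also gives the bound $O(\Delta_K^\varepsilon e^{|\mathbf y|})$. A weighted geometric mean of the two bounds yields (3.2) for every $\vartheta<1$, with $g_K=\Delta_K^\varepsilon E_K^{-\vartheta n/2}$.

If $d=2$, there are $O(Y)$ fields with $\Delta_K\leqslant Y$. So $\sum_Kg_K$ converges for $n\geqslant3$, when $\vartheta$ is close to $1$ and $\varepsilon$ is small.

In general, a field with $\delta_K\leqslant Y$ is defined by a polynomial whose coefficients give a point of $\mathbb P^d(k)$ of height $O(Y)$ relative to $k$. By Schanuel's theorem there are $O(Y^{d+1})$ such points. Using Lemma 3.2(ii) to absorb $\Delta_K^\varepsilon$, we see that $\sum_Kg_K$ converges for suitable $\vartheta$ and $\varepsilon$ as soon as $n>2d+2$. In both cases Proposition 3.9 applies. $\square$

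## 4. Comparison with the Batyrev–Manin conjecture

### 4.1. The exponents

Let $n\geqslant3$ and $W=\operatorname{Sym}^dX$. The map $X^d\to W$ is étale in codimension one. Hence $-K_W$ pulls back to $-K_{X^d}$, and $H$ is an anticanonical height on $W$. The variety $W$ is $\mathbb Q$-factorial, and $\operatorname{Pic}(W)_{\mathbb Q}=\operatorname{Pic}(X^d)_{\mathbb Q}^{\mathfrak S_d}$ has dimension $r$.

A non-trivial permutation with $j$ cycles acts at its fixed points with age $n(d-j)/2>1$. By the Reid–Tai criterion, $W$ has terminal singularities. For a resolution $\pi:\widetilde W\to W$, the class $K_{\widetilde W}+\pi^*(-K_W)$ is therefore a combination of all the exceptional divisors, with positive coefficients. The smallest face of the pseudo-effective cone containing it has codimension $r$.

The invariants of Batyrev and Manin are thus $a=1$ and $b=r$, in agreement with (1.2).

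### 4.2. The constant

Let $f$ be the number of maximal cones of the fan. Let $s_1$ and $s_2$ be the numbers of real and complex places of $K$, and let $\kappa_K$ be the residue of $\zeta_K$ at $1$. For the height (2.1), Peyre's constant is
$$c(X_K)=\alpha(X)\,\frac{\kappa_K^r\,(2^nf)^{s_1}((2\pi)^nf)^{s_2}}{\Delta_K^{n/2}}\prod_{\mathfrak p}\Big(1-\frac1{\mathrm N\mathfrak p}\Big)^r\frac{\#X(\mathbb F_{\mathfrak p})}{(\mathrm N\mathfrak p)^n},$$
where
$$\alpha(X)=\frac1{(r-1)!}\int_{\operatorname{Eff}(X)^\vee}e^{-\langle-K_X,z\rangle}\,dz .$$
For $X=\mathbb P^n$, the series in (1.2) is the sum of Schanuel constants found by Schmidt, Gao and Widmer, normalised so as to count closed points. For $d=2$ and $k=\mathbb Q$, it is the sum over quadratic fields considered in [BDLPR].

### 4.3. The exceptional set

The set removed from $W(k)$ consists of the reducible cycles and the points outside $U$. It is thin, and neither part can be omitted in general.

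For the first part, apply Lemma 3.8 to the toric variety $X^d$ over $k$. It shows that the sums of $d$ rational points lying in $U$ already contribute $\gg B(\log B)^{dr-1}$.

For the second part, take $X=\mathbb P^1\times X'$. By [MV], the points $(\xi,1)$ with $[k(\xi):k]=d$ contribute $\gg B^{(d+1)/2}$.
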